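\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage[bookmarksnumbered]{hyperref}

\title{Projections of Gibbs States in Two and Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}

\newcommand{\set}[1]{\left\{ #1 \right\}}
\newcommand{\abs}[1]{\left| #1 \right|}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\inn}[1]{\left\langle #1 \right\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
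\newcommand{\V}{\mathbb{V}}
\newcommand{\Prob}{\mathbb{P}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\G{\mathcal{G}}
\def\K{\mathcal{K}}
\def\T{\mathcal{T}}

\begin{document}
\maketitle

\begin{abstract}
We prove that in dimension two the conditional probabilities of a projected Gibbs state almost surely do not depend on the hidden symbols at infinity. This holds at every temperature, for all 1-block factor maps on full shifts and for 1-block maps with a safe symbol on shifts of finite type. As a consequence the projection of a Gibbs state on a full shift retains the Gibbs property at all but a vanishing proportion of the sites of a typical configuration. We also obtain the translation invariant case of the conjectures of Rebeschini and van Handel on conditional mixing and filter stability. In dimension three and higher we show that the theorem is false. The main idea is to apply the rounding argument of Aizenman and Wehr to a likelihood ratio.
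\end{abstract}

\section{Introduction}

The image of a Gibbs state under a factor map may or may not be a Gibbs state. What decides the matter is the behavior of the hidden symbols once their image has been fixed. In dimension one Piraino \cite{Pir18} showed, by a cone contraction, that for a fiber-wise mixing factor map the hidden symbols forget their boundary condition exponentially fast, uniformly in the image. It follows that H\"older Gibbs states project to H\"older Gibbs states, which completed the work of \cite{CU03,CU11,KP11,Kem11,Ver11}. In higher dimensions this breaks down even for full shifts. Over certain images the hidden symbols undergo a phase transition, and this can destroy the Gibbs property of the projection \cite{GP79,EFS93}. The gap between the two situations is pointed out at the end of \cite{Pir20}. The images used in the classical counterexamples are, however, very atypical. So one can ask whether hidden boundary conditions are still forgotten over \emph{typical} images.

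Positive results in this direction have mostly relied on a small parameter or on monotonicity, see for instance \cite{BKL98,FLR03}. Rebeschini and van Handel \cite{RvH15} found that in the plane a hidden phase transition can occur over typical images, through the breaking of a symmetry which the observations cannot see. They conjectured that this does not happen for observations without symmetry, and formulated this for binary symbols seen through a binary symmetric channel, both for Markov fields on $\Z^2$ (conditional mixing) and for Markov chains on $\set{\pm1}^{\Z}$ (stability of the filter). For translation invariant models, entropy arguments give versions in which only the lexicographic past is observed or time is continuous \cite{RvH15}. Related arguments apply for almost every amount of added side information \cite{EM21}. They do not reach a given discrete model with all of its observations. We show that the answer depends on the dimension: it is yes in dimension two and no from dimension three on.

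In what follows $\A,\B$ are finite alphabets, $\Lambda_n=[-n,n]^d\cap\Z^d$, and $\Sigma\subseteq\A^{\Z^d}$ is a shift of finite type whose forbidden patterns have diameter at most $r$. We fix a translation invariant interaction $\Phi_Q:\A^Q\to\R$, indexed by finite sets $Q\subset\Z^d$, with
\begin{equation}\label{regular}
\sum_{Q\ni0}(1+\diam Q)\norm{\Phi_Q}_\infty<\infty .
\end{equation}
Finite range interactions and H\"older potentials are of this form. A \emph{Gibbs state} is a translation invariant probability measure $\mu$ on $\Sigma$ whose conditional law on each finite set $D$, given the symbols outside $D$, is proportional to $\exp\sum_{Q\cap D\neq\emptyset}\Phi_Q$ on the admissible patterns. We write $X$ for a field with law $\mu$, and $Y_v=\pi(X_v)$ for its image under a map $\pi:\A\to\B$. No uniqueness, mixing or ergodicity is assumed.

\begin{definition}
A symbol $*\in\B$ is \emph{safe} for $\pi$ if every $x\in\Sigma$ can be altered at the origin alone to give a point $x'\in\Sigma$ with $\pi(x'_0)=*$.
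\end{definition}

On a full shift every symbol in the range of $\pi$ is safe. Decimation, majority rule and all other maps acting on disjoint blocks are therefore covered, after the sites are regrouped. Our main result is the following.

\begin{theorem}\label{mainthm}
Let $d=2$, let $\mu$ be a Gibbs state and suppose that $\pi$ has a safe symbol. Assume that either
\begin{enumerate}
\item[(i)] $O=\Z^2$ and $\Delta$ is any finite set, or
\item[(ii)] $O=\set{v:v_2\le0}$ and $\Delta$ is a finite subset of the line $v_2=0$.
\end{enumerate}
Then almost surely, for all $b\in\B^\Delta$,
\[
\lim_{n\to\infty}\mu\left(Y_\Delta=b\mid Y_{O\setminus\Delta},X_{\Lambda_n^c}\right)=\mu\left(Y_\Delta=b\mid Y_{O\setminus\Delta}\right).
\]
\end{theorem}

Thus a hidden phase transition over typical images, if there is one, has no effect on the conditional probabilities of the projection. From this we recover a form of the Gibbs property itself. Suppose that $\Sigma$ is a full shift and $\pi$ is onto, and put $\nu=\pi_*\mu$. For a finite pattern $z\in\B^L$ and $v\in L$, let $\nu_v(\cdot\mid z)$ be the law of $Y_v$ given that $Y$ agrees with $z$ on $L\setminus\set{v}$. Define
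\[
\osc_n(y)=\sup_{z,z'}\frac1{\abs{\Lambda_n}}\sum_{v\in\Lambda_n}\norm{\nu_v(\cdot\mid z)-\nu_v(\cdot\mid z')}_1 ,
\]
where $z,z'$ range over \emph{all} finite patterns extending $y_{\Lambda_n}$. When $\nu$ is a Gibbs state, $\osc_n\to0$ uniformly.

\begin{theorem}\label{densitythm}
For every Gibbs state on a two dimensional full shift and every onto map $\pi$ we have $\int\osc_n\,d\nu\to0$.
\end{theorem}

When the observations have no symmetry, Theorem \ref{mainthm} excludes the hidden phase transition altogether. Call a stochastic matrix $K$ a \emph{faithful channel} if its rows are linearly independent and one of its columns is strictly positive. Examples are the binary symmetric channels with error probability different from $0,\frac12,1$, and the erasure channels with erasure probability different from $0,1$. A field $S$ is \emph{observed through} $K$ if, given $S$, the $Y_v$ are independent with laws $K(S_v,\cdot)$.

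\begin{corollary}\label{filtercor}
Let $S$ be a field on $\Z^2$ whose law is a Gibbs state, observed through a faithful channel.
\begin{enumerate}
\item For every finite $\Delta$, almost surely
\[
\Prob(S_\Delta=\cdot\mid Y,S_{\Lambda_n^c})\to\Prob(S_\Delta=\cdot\mid Y).
\]
\item Suppose that the rows $(S^t)_{t\in\Z}$ of $S$ form a Markov chain. Then for every function $f$ of finitely many symbols of a row,
\[
\lim_{t\to\infty}\E\abs{\E[f(S^t)\mid S^0,Y^1,\dots,Y^t]-\E[f(S^t)\mid Y^1,\dots,Y^t]}=0 .
\]
\end{enumerate}
\end{corollary}

Part 2 applies to every chain which updates its sites independently by a finite range rule and whose law is invariant in space and time. Indeed such a law is a Gibbs state, with the logarithms of the local transition probabilities as interaction and with the transitions of probability zero forbidden. So the corollary proves both conjectures of \cite{RvH15} for translation invariant models. The restriction to two dimensions cannot be removed.

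\begin{theorem}\label{threethm}
For every $d\ge3$ there are a finitely dependent field $S$ on $\Z^d$, whose law is a Gibbs state, and a faithful channel such that the following holds with probability at least $1/4$. The law of $S_0$ given $Y$ and $S_{\Lambda_n^c}$ is a point mass for every $n$, but the law of $S_0$ given $Y$ has no atom of mass greater than $1/2$. In particular part 1 of Corollary \ref{filtercor} and case (i) of Theorem \ref{mainthm} are false in these dimensions.
\end{theorem}

The proof of Theorem \ref{mainthm} compares the likelihood of the image in a box of side $n$ with and without knowledge of the hidden symbols at infinity. The logarithm of the ratio is at most of the order $n^{d-1}$ of the boundary. We show that if the hidden symbols matter at all, then it has Gaussian fluctuations of order $n^{d/2}$. In dimension two these statements are incompatible. This scheme is due to Aizenman and Wehr \cite{AW90}, who used it to rule out first order transitions in systems with independent disorder; see \cite{DHP24} for quantitative versions. In our problem the disorder is the image $Y$, which is not independent, and we need a local conclusion rather than the equality of two spatial averages. We obtain independence by conditioning on most of the \emph{hidden} field, and the local conclusion from the positivity of relative entropy.

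The example in Theorem \ref{threethm} is a self-dual network of random linear constraints. We analyze it with the Peierls argument of Ding and Zhuang \cite{DZ24}, with linear duality in place of their spin flip. That random networks behave like Ising models is familiar from \cite{HNQ16}.

Some hypothesis on $\pi$ is needed in Theorem \ref{mainthm}, just as in dimension one.

\begin{example}
Let $(\epsilon_v)_{v\in\Z^2}$ be independent fair signs, let $X_v=(\epsilon_v,\epsilon_{v+(1,0)})$ and let $\pi$ be the product of the two entries. There is no safe symbol. The $Y_v$ are independent fair signs, and yet $Y_0$ is determined by the other $Y_v$ together with $X_{\Lambda_n^c}$, for every $n$.
\end{example}

We close the introduction by quoting the two tools that we need. The first is the martingale central limit theorem.

\begin{theorem}\label{clt}
(\cite{HH80}, Theorem 3.2) For each $n$ let $(\xi_{n,i})_i$ be a finite martingale difference sequence. If $\E\max_i\xi_{n,i}^2\to0$ and $\sum_i\xi_{n,i}^2$ tends in probability to a constant $s^2$, then $\sum_i\xi_{n,i}$ tends in law to a centered Gaussian of variance $s^2$.
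\end{theorem}

The second is the coarse graining of Fisher, Fr\"ohlich and Spencer. Let $\mathfrak A$ be the family of finite sets $A\subset\Z^3$ such that $0\in A$ and both $A$ and $A^c$ are connected. Write $\partial A$ for the set of edges leaving $A$. Let $A_j$ be the union of those cubes of the dyadic grid of side $2^j$ which have at least half of their sites in $A$, so that $A_0=A$.

\begin{proposition}\label{coarse}
(\cite{FFS84}, see also \cite{Bov06}, Section 7.1) There is a constant $C$ with the following property. If $A\in\mathfrak A$ and $\abs{\partial A}=n$, then $\abs{A_j\triangle A_{j+1}}\le C2^jn$, and $A_j=\emptyset$ when $4^j>Cn$. As $A$ ranges over all such sets, $A_j$ takes at most $\exp(C(j+1)4^{-j}n)$ values.
\end{proposition}

\section{Proof of Theorem \ref{mainthm}}

\begin{notation}
For a finite set $D\subset O$ and $b\in\B^D$ put
\[
\T_D=\bigcap_n\sigma(Y_{O\setminus D},X_{\Lambda_n^c}),\qquad
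p_D(b)=\mu(Y_D=b\mid Y_{O\setminus D}),\qquad
q_D(b)=\mu(Y_D=b\mid\T_D),
\]
and
\[
F_D=\log\frac{q_D(Y_D)}{p_D(Y_D)} .
\]
The letter $C$ denotes a constant which may change from line to line.
\end{notation}

By the reverse martingale theorem $q_\Delta(b)$ is the limit in Theorem \ref{mainthm}. Moreover
\[
\E F_D=H(Y_D\mid Y_{O\setminus D})-H(Y_D\mid\T_D)
\]
is the expected relative entropy of $q_D$ with respect to $p_D$. So our task is to prove that $\E F_\Delta=0$.

Both $p_D$ and $q_D$ are functions of $X_{D^c}$, and they are covariant under the translations preserving $O$. We have $\mu(q_D(Y_D)\le\varepsilon)\le\abs{\B}^{\abs D}\varepsilon$, and the same for $p_D$, so $F_D\in L^2$. Since $*$ is safe, the constant pattern $*$ on $D$ has conditional probability at least some $c_D>0$ given $X_{D^c}$. Hence $p_D(*),q_D(*)\in[c_D,1]$.

\begin{lemma}\label{sizelemma}
\begin{enumerate}
\item If $D'\subset D$, then $F_D-F_{D'}$ is a function of $X_{\Z^2\setminus D'}$ and has non-negative mean.
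\item If $D\subset O\cap\Lambda_n$ and $n\ge1$, then $\E(\abs{F_D}-Cn)^+\le1$.
\item In case (ii), $\E\abs{F_D}\le C$ for all finite subsets $D$ of the line $v_2=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $p''$ and $q''$ be the marginals of $p_D$ and $q_D$ on $D''=D\setminus D'$. Then $p_D(Y_D)=p''(Y_{D''})\,p_{D'}(Y_{D'})$. The same identity holds if we also condition on $X_{\Lambda_n^c}$, and so in the limit it holds for $q$. Therefore
\[
F_D-F_{D'}=\log\frac{q''(Y_{D''})}{p''(Y_{D''})} .
\]
This does not involve $X_{D'}$, and its mean is an expected relative entropy.

2. By \eqref{regular}, the sum of $\norm{\Phi_Q}_\infty$ over the sets $Q$ meeting both $\Lambda_n$ and $\Lambda_n^c$ is at most $Cn$. Let $\xi$ be the restriction of $X$ to $\Lambda_{n+r}\setminus\Lambda_n$, which takes at most $e^{Cn}$ values. Two configurations on $\Lambda_n^c$ with the same $\xi$ admit the same patterns on $\Lambda_n$. Hence
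\begin{equation}\label{boundary}
\text{the conditional laws they induce on }\Lambda_n\text{ agree up to a factor }e^{Cn}.
\end{equation}
Let $w$ be the conditional probability, given $Y_{O\setminus D}$, of the value which $\xi$ actually takes. Then $\E w^{-1}\le e^{Cn}$, and by \eqref{boundary}
\[
\mu(Y_D=b\mid Y_{O\setminus D},X_{\Lambda_n^c})\le e^{Cn}\mu(Y_D=b\mid Y_{O\setminus D},\xi)\le e^{Cn}p_D(b)\,w^{-1}.
\]
Conditioning on $\T_D$ gives $e^{F_D}\le e^{Cn}\E[w^{-1}\mid\T_D]$, and so $\E e^{F_D}\le e^{Cn}$. On the other hand $\E e^{-F_D}\le\E\sum_bp_D(b)=1$. Thus $\E e^{\abs{F_D}}\le e^{Cn}$, and the claim follows from $u^+\le e^u$.

3. Since $\E e^{-F_D}\le1$ we have $\E\abs{F_D}\le\E F_D+2$. By part 1 it is enough to bound $\E F_D$ when $D=[-n,n]\times\set0$ with $n\ge1$. For $\abs j\le n$ let $D_j$ be the row of $\Lambda_n$ at height $j$, and let $D_{<j}$ be the union of the rows of $\Lambda_n$ below it. Translate $O$ and $D$ upwards by $j$. The translate of $\sigma(Y_{O\setminus D})$ contains $\sigma(Y_{D_{<j}})$, and the translate of $\T_D$ is contained in $\sigma(Y_{D_{<j}},X_{\Lambda_n^c})$. Therefore
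\[
\E F_D\le H(Y_{D_j}\mid Y_{D_{<j}})-H(Y_{D_j}\mid Y_{D_{<j}},X_{\Lambda_n^c}).
\]
Summing over $j$ and using \eqref{boundary},
\[
(2n+1)\,\E F_D\le H(Y_{\Lambda_n})-H(Y_{\Lambda_n}\mid X_{\Lambda_n^c})\le H(\xi)+Cn\le Cn .\qedhere
\]
\end{proof}

We next produce independent variables. Let $\Gamma=N\Z^2$ in case (i) and $\Gamma=N\Z\times\set0$ in case (ii), where $N>\diam\Delta+r$. We call the sets $\Delta_v=v+\Delta$, $v\in\Gamma$, \emph{cells}. For a finite range interaction and large $N$ the cells are independent given all the other symbols. For general $\Phi$ we use a device in the style of Edwards and Sokal \cite{ES88}.

\begin{lemma}\label{environment}
On an enlarged probability space there is a random object $Z$, jointly $\Gamma$-stationary with $X$, which determines $X$ off the cells and determines a set of \emph{frozen} cells, such that:
\begin{enumerate}
\item given $Z$, the variables $X_{\Delta_v}$, $v\in\Gamma$, are independent;
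\item $\Prob(Y_\Delta=*\mid Z)>0$ whenever $\Delta$ is not frozen;
\item the probability that $\Delta$ is frozen tends to $0$ as $N\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
By adding constants we may assume that $\Phi_Q\ge0$. Call $Q$ \emph{long} if it meets at least two cells. Given $X$, mark each long set $Q$ independently with probability $1-e^{-\Phi_Q(X_Q)}$. A cell is frozen if it meets a marked set. Let $Z$ consist of the marks and of all symbols of $X$ outside the unfrozen cells.

Let $D$ be a finite union of cells. Condition on the marks and on $X_{D^c}$, and suppose that no cell of $D$ is frozen. Every long set $Q$ meeting $D$ is then unmarked. It contributes the factor $e^{-\Phi_Q}$ to the conditional weight of $X_D$, which cancels its Gibbs weight. Each remaining set $Q$, and each forbidden pattern, meets at most one cell. So the conditional law of $X_D$ is a product over the cells of $D$. Each factor depends only on the symbols off the cells and charges every admissible pattern. This is then also the law of $X_D$ given $Z$. As frozen cells are determined by $Z$ and $*$ is safe, we obtain 1 and 2.

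Finally, $\Delta$ is frozen with probability at most $\sum\norm{\Phi_Q}_\infty$, the sum being over the sets $Q$ that meet $\Delta$ and have diameter at least $N-\diam\Delta$. This gives 3.
\end{proof}

We can now prove the main theorem. Lemma \ref{sizelemma} bounds the likelihood ratio, and Lemma \ref{environment} lets us write its fluctuating part as a martingale.

\begin{proof}
(of Theorem \ref{mainthm}) Fix $N$ and order $\Gamma$ lexicographically. Put
\[
\G_v=\sigma(Z,X_{\Delta_w}:w\le v),\qquad\G_v^-=\sigma(Z,X_{\Delta_w}:w<v),
\]
and
\[
M_v=\E[F_{\Delta_v}\mid\G_v]-\E[F_{\Delta_v}\mid\G_v^-].
\]
The $M_v$ form a stationary, square integrable field of martingale differences. We first show that $M_0=0$.

Let $V=\Gamma\cap\Lambda_n$, let $D$ be the union of the cells $\Delta_v$ with $v\in V$, and set
\[
R_V=\E[F_D\mid Z,X_D]-\E[F_D\mid Z].
\]
Define $M_v^V$ in the same way as $M_v$, but with $w$ restricted to $V$ in both $\sigma$-algebras. Reveal the cells of $D$ one at a time, in order. By part 1 of Lemma \ref{sizelemma}, $F_D-F_{\Delta_v}$ does not depend on the cell $\Delta_v$. By conditional independence it therefore contributes nothing to the increment at $v$. Hence
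\[
R_V=\sum_{v\in V}M_v^V .
\]
Conditional independence also gives $\E[M_v^V\mid\G_v^-]=0$, so the variables $M_v^V-M_v$ are orthogonal. Their $L^2$ norms are uniformly bounded. By the martingale convergence theorem, these norms tend to zero as the distance from $v$ to $\Gamma\setminus V$ tends to infinity. Thus, as $n\to\infty$,
\begin{equation}\label{approx}
\abs V^{-1/2}\Big\|R_V-\sum_{v\in V}M_v\Big\|_2\to0 .
\end{equation}

Let $\mathcal I$ be the $\sigma$-algebra of $\Gamma$-invariant events of $(X,Z)$. An invariant event can be approximated by events depending on $Z$ and finitely many cells, and by translating we can move these cells arbitrarily far away. Kolmogorov's zero-one law, applied conditionally on $Z$, shows that $\mathcal I\subset\sigma(Z)$ up to null sets. So the $M_v$ are still martingale differences on almost every ergodic component. On such a component the hypotheses of Theorem \ref{clt} hold for $(\abs V^{-1/2}M_v)_{v\in V}$, by the ergodic theorem and the uniform integrability of the $M_v^2$. Integrating over the components and using \eqref{approx}, we find that
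\[
\abs V^{-1/2}R_V\to s\,\mathcal N\quad\text{in law},\qquad s^2=\E[M_0^2\mid\mathcal I],
\]
where $\mathcal N$ is a standard Gaussian independent of $s$.

On the other hand there is a constant $C_N$, independent of $n$, with
\[
\E\big(\abs{F_D}-C_N\abs V^{1/2}\big)^+\le C .
\]
In case (ii) this is part 3 of Lemma \ref{sizelemma}. In case (i) it is part 2, because $\abs V^{1/2}$ is comparable to $n$; here we use in an essential way that $d=2$. By Jensen's inequality the same bound holds for every conditional expectation of $F_D$. Therefore $\E(\abs{R_V}-2C_N\abs V^{1/2})^+\le2C$, and $\abs{s\,\mathcal N}\le2C_N$ almost surely. A Gaussian is unbounded, so $s=0$ and $M_0=0$.

Conditioning the identity $M_0=0$ on $(Z,X_\Delta)$ gives
\begin{equation}\label{flat}
\E[F_\Delta\mid Z,X_\Delta]=\E[F_\Delta\mid Z].
\end{equation}
Now put
\[
G=\log\frac{q_\Delta(*)}{p_\Delta(*)} .
\]
This is a bounded function of $X_{\Delta^c}$, so \eqref{flat} holds for $G$ as well, and hence for $F_\Delta-G$. But $F_\Delta-G$ vanishes on the event $Y_\Delta=*$. Consequently $\E[F_\Delta-G\mid Z]=0$ wherever $\Prob(Y_\Delta=*\mid Z)>0$, and in particular whenever $\Delta$ is not frozen. Since $\E[q_\Delta(*)\mid Y_{O\setminus\Delta}]=p_\Delta(*)$, Jensen's inequality gives $\E G\le0$. Altogether
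\[
0\le\E F_\Delta\le\E[F_\Delta-G]\le\norm{F_\Delta-G}_2\,\Prob(\Delta\text{ is frozen})^{1/2}.
\]
Neither $F_\Delta$ nor $G$ depends on $N$. Letting $N\to\infty$ we obtain $\E F_\Delta=0$, as required.
\end{proof}

\section{Proofs of Theorem \ref{densitythm} and Corollary \ref{filtercor}}

Theorem \ref{mainthm} concerns boundary conditions drawn from the Gibbs state. To pass to arbitrary ones we show that, on average over the sites of a box, they produce another Gibbs state with the same projection.

\begin{proof}
(of Theorem \ref{densitythm}) Write $\sigma^v$ for the shift, $\nu[z]$ for the measure of the cylinder defined by $z$, and $z^{v\to b}$ for the pattern $z$ with its symbol at $v$ replaced by $b$. Let $\gamma_k^x$ be the Gibbs distribution on $\Lambda_k$ with boundary condition $x$. With $y$ the restriction of $\pi(x)$ to $\Lambda_k$, put
\[
\rho_k(x,b)=\frac{\gamma_k^x(Y_{\Lambda_k}=y^{0\to b})}{\gamma_k^x(Y_{\Lambda_k}=y)} .
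\]
These functions are continuous in $x$ and bounded uniformly in $k$. Let $\rho(y,b)$ be the ratio of the conditional $\nu$-probabilities of the symbols $b$ and $y_0$ at the origin, given $y$ elsewhere. If $\mu'$ is \emph{any} Gibbs state for $\Phi$ with $\pi_*\mu'=\nu$, then Theorem \ref{mainthm} gives
\begin{equation}\label{odds}
\rho_k(x,b)\to\rho(\pi x,b)\quad\text{in }L^1(\mu').
\end{equation}
Also, if $z\in\B^L$ and $v+\Lambda_k\subset L$, then conditioning on the symbols outside $v+\Lambda_k$ shows that
\begin{equation}\label{average}
\rho_v(z,b):=\frac{\nu[z^{v\to b}]}{\nu[z]}=\int\rho_k(\sigma^vx,b)\,d\mu(x\mid Y_L=z).
\end{equation}

Fix $\varepsilon>0$. Choose functions $\tilde\rho(\cdot,b)$ of finitely many coordinates with $\sum_b\int\abs{\rho-\tilde\rho}\,d\nu<\varepsilon$. For each $n$ and each $y\in\B^{\Lambda_n}$ let $z_n(y)$ be an arbitrary finite extension of $y$. We claim that
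\begin{equation}\label{claim}
\limsup_{n\to\infty}\sum_y\nu[y]\,\frac1{\abs{\Lambda_n}}\sum_{v,b}\abs{\rho_v(z_n(y),b)-\tilde\rho(\sigma^vy,b)}\le\varepsilon .
\end{equation}
Here and below we leave out the sites $v$ within a fixed distance of $\Lambda_n^c$, which does not affect any limit.

Let $P_n$ be the mixture, with weights $\nu[y]$, of the measures $\mu$ conditioned on the image showing the pattern $z_n(y)$. Pass to a subsequence which realizes the upper limit in \eqref{claim} and along which $\abs{\Lambda_n}^{-1}\sum_{v\in\Lambda_n}\sigma^v_*P_n$ converges to a measure $\mu'$. Then $\mu'$ is translation invariant and $\pi_*\mu'=\nu$. On a full shift \eqref{boundary} holds for any two boundary conditions, so $P_n[a]\le e^{Cn}\mu[a]$ for all $a\in\A^{\Lambda_n}$. The relative entropy of $P_n$ with respect to $\mu$ on $\Lambda_n$ is therefore $o(\abs{\Lambda_n})$. By the subadditivity and upper semicontinuity of entropy, $\mu'$ is an equilibrium state for $\Phi$. Equilibrium states on a full shift are Gibbs states (\cite{Geo11}, Theorem 15.39), so \eqref{odds} applies to $\mu'$. By \eqref{average} and the continuity of $\rho_k$, the left side of \eqref{claim} is at most
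\[
\sum_b\int\abs{\rho_k(x,b)-\tilde\rho(\pi x,b)}\,d\mu'(x)
\]
for every $k$. Letting $k\to\infty$ proves the claim.

The vector $\nu_v(\cdot\mid z)$ is the normalization of $\rho_v(z,\cdot)$, whose sum is at least $1$. Hence
\[
\norm{\nu_v(\cdot\mid z)-\nu_v(\cdot\mid z')}_1\le2\norm{\rho_v(z,\cdot)-\rho_v(z',\cdot)}_1 .
\]
Apply \eqref{claim} to two extensions $z_n(y)$ and $z'_n(y)$ which realize $\osc_n(y)$ to within $1/n$. We get $\limsup\int\osc_n\,d\nu\le4\varepsilon$, and $\varepsilon$ was arbitrary.
\end{proof}

\begin{proof}
(of Corollary \ref{filtercor}) The pair $X=(S,Y)$ is again a Gibbs state: we forbid the pairs of symbols on which $K$ vanishes and add the single site term $\log K$. A strictly positive column of $K$ is a safe symbol for the map $(s,y)\mapsto y$.

Let $O$ and $\Delta$ be as in Theorem \ref{mainthm}. Let $\alpha_n$ be the law of $S_\Delta$ given $(Y_{O\setminus\Delta},X_{\Lambda_n^c})$, and let $\alpha$ be its law given $Y_{O\setminus\Delta}$. The theorem says that $\alpha_nK^{\otimes\Delta}\to\alpha K^{\otimes\Delta}$. The rows of $K^{\otimes\Delta}$ are linearly independent, so $\alpha_n\to\alpha$. Conditioning further on $Y_\Delta$, by Bayes' formula, gives almost surely
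\begin{equation}\label{posterior}
\Prob(S_\Delta=\cdot\mid Y_O,X_{\Lambda_n^c})\to\Prob(S_\Delta=\cdot\mid Y_O).
\end{equation}
In case (i) this is part 1.

For part 2 use case (ii), and shift time by $-t$. By the Markov property the first conditional expectation becomes $\E[f(S^0)\mid Y_O,(S^u)_{u\le-t}]$. The $\sigma$-algebra here lies between $\sigma(Y_O)$ and $\sigma(Y_O,X_{\Lambda_{t-1}^c})$, so by \eqref{posterior} this tends to $\E[f(S^0)\mid Y_O]$ in $L^1$. The second becomes $\E[f(S^0)\mid Y^{1-t},\dots,Y^0]$, which has the same limit by the martingale convergence theorem.
\end{proof}

\section{Proof of Theorem \ref{threethm}}

It is enough to treat $d=3$, since for larger $d$ we can place independent copies of the example on parallel three dimensional sublattices.

\begin{notation}
Let $\F$ be the field with two elements and let $k$ be a large integer. A \emph{labelling} $t$ assigns a vector in $\F^k$ to every edge of $\Z^3$. For a vertex $v$, let $t_v\in\V=\F^{6k}$ be the list of the labels of the six edges at $v$. Let $\omega=(U_v)_{v\in\Z^3}$ be independent, each uniformly distributed among \emph{all} linear subspaces of $\V$, and put
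\[
h_v=\dim U_v-3k,\qquad h(D)=\sum_{v\in D}h_v .
\]
For a finite set $D$, let $\K(D)$ be the space of labellings which are supported on the edges with both ends in $D$ and satisfy $t_v\in U_v$ for all $v$. Let $\kappa(D)$ be its dimension, and let $\kappa^*(D)$ be the dimension obtained with $U_v^\perp$ in place of $U_v$. Finally, $\omega^A$ is the result of replacing $U_v$ by $U_v^\perp$ for all $v\in A$. This preserves the law of $\omega$ and changes the sign of $h_v$ on $A$.
\end{notation}

The example is as follows. Let $S=(S_v)$ come from a labelling with independent uniform labels, independent of $\omega$, and let $Y_v$ be the affine subspace $S_v+U_v$. The field $S$ is finitely dependent, and its law is a Gibbs state for the zero interaction on the shift of finite type of all labellings. The channel returns a uniformly random affine subspace containing its input. It is faithful, because the output $\set s$ is possible only for the input $s$, and the output $\V$ is possible for every input.

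The number of $a$-dimensional subspaces of $\F^u$ lies between $2^{a(u-a)}$ and $4\cdot2^{a(u-a)}$. It follows that, for all $k$,
\begin{equation}\label{htails}
\Prob(h_v=i)\le4\cdot2^{-i^2},\qquad\frac1{20}\le\Prob(h_v>0)=\Prob(h_v<0)\le\frac12 .
\end{equation}
Fix a box $\Lambda$ containing the origin. For a finite set $A$ define
\[
f(\omega)=\kappa(\Lambda)-\tfrac12h(\Lambda),\qquad\delta_A=f(\omega^A)-f(\omega).
\]

\begin{lemma}\label{chaining}
The probability that $\delta_A>\tau\abs{\partial A}$ for some $A\in\mathfrak A$ tends to zero as $\tau\to\infty$, uniformly in $k$ and $\Lambda$.
\end{lemma}

\begin{proof}
All constants in this proof are absolute. Fix $v\in\Lambda$ and all the subspaces other than $U_v$. Then $\kappa(\Lambda)$ is a constant plus $\dim(T\cap U_v)$, where $T\subseteq\V$ is the space of values $t_v$ of the labellings inside $\Lambda$ that satisfy all the other constraints.

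Let $u=\dim T$, condition on $\dim U_v=j$, and put $g=(u+j-6k)^+$. Always $\dim(T\cap U_v)\ge g$. A given $a$-dimensional subspace lies in $U_v$ with probability at most $2^{-a(6k-j)}$. Taking $a=g+i$ with $i\ge1$, we get
\[
\Prob\big(\dim(T\cap U_v)\ge g+i\ \big|\ \dim U_v=j\big)\le4\cdot2^{a(u-a)-a(6k-j)}\le4\cdot2^{-i^2}.
\]
Since $g$ differs from $(u-3k)^+$ by at most $\abs{h_v}$, this and \eqref{htails} show that $f$, as a function of $U_v$ alone, has uniform Gaussian tails about a constant. Writing $\E_v$ for the expectation over $U_v$, we conclude that $\E_ve^{\lambda(f-\E_vf)}\le e^{C\lambda^2}$ for all real $\lambda$.

Now let $B$ be a finite set and let $\bar f$ be the mean of $f$ given the subspaces outside $B$. Revealing the subspaces in $B$ one at a time, and applying Jensen's inequality to each increment, gives $\E e^{\lambda(f-\bar f)}\le e^{C\lambda^2\abs B}$. Take $B=A\triangle A'$. Then $\omega^A$ and $\omega^{A'}$ both have the law of $\omega$ and agree off $B$, so $\bar f(\omega^A)=\bar f(\omega^{A'})$. Therefore
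\begin{equation}\label{increments}
\Prob(\abs{\delta_A-\delta_{A'}}>\lambda)\le4\exp\left(-\frac{c\lambda^2}{\abs{A\triangle A'}}\right).
\end{equation}

Suppose that $A\in\mathfrak A$, $\abs{\partial A}=n$ and $\delta_A>\tau n$. We have $\delta_\emptyset=0$ and $\sum_{j\ge0}2^{-j/4}<7$. So there is a $j$ with $4^j\le Cn$ such that $\delta_{A_j}-\delta_{A_{j+1}}>\tau n2^{-j/4}/7$. By Proposition \ref{coarse} and \eqref{increments}, for given $n$ and $j$ the probability that this occurs for some $A$ is at most
\[
4\exp\left(C(j+1)4^{-j}n-c\tau^22^{-3j/2}n\right).
\]
For large $\tau$ this is at most $4\exp(-c'\tau^2n^{1/4})$. The sum of these bounds over $j$ and $n$ tends to zero as $\tau\to\infty$.
\end{proof}

\begin{lemma}\label{peierls}
Let $\theta_k$ be the probability that there is a finitely supported labelling $t$ with $t_0\ne0$ and $t_v\in U_v$ for all $v$. Then $\theta_k\to0$ as $k\to\infty$.
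\end{lemma}

\begin{proof}
Let $\beta(\omega)$ be the proportion of the labellings $t\in\K(\Lambda)$ with $t_0\ne0$. By linearity $\beta$ is either zero or at least $1/2$. So it is enough to show that $\Prob(\beta\ge1/2)\to0$ uniformly in $\Lambda$.

Given $t\in\K(\Lambda)$ with $t_0\neq0$, take the connected component of the origin in $\set{v:t_v\ne0}$ and fill in its holes. This gives a set $A\in\mathfrak A$ with $A\subseteq\Lambda$. Let $I$ be the set of vertices of $A$ all of whose neighbors lie in $A$. The edges of $\partial A$ carry the label zero, and $t_v\ne0$ for every $v\in A\setminus I$. Thus $t$ is the sum of an element of $\K(\Lambda\setminus A)$ and an element of $\K(A)$ which is non-zero at every vertex of $A\setminus I$. Let $N_A$ be the number of elements of the latter kind. Then
\[
\beta\le\sum_AN_A\,2^{\kappa(\Lambda\setminus A)-\kappa(\Lambda)},
\]
the sum being over $A\in\mathfrak A$ contained in $\Lambda$.

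For the configuration $\omega^A$ the dimension of $\K(\Lambda)$ is at least $\kappa^*(I)+\kappa(\Lambda\setminus A)$, because we can add a dual solution supported in $I$ to a solution supported in $\Lambda\setminus A$. Hence
\[
\delta_A\ge\kappa^*(I)+\kappa(\Lambda\setminus A)-\kappa(\Lambda)+h(A),
\]
and so
\begin{equation}\label{peierlssum}
\beta\le\sum_AW_A2^{\delta_A},\qquad\text{where }W_A=N_A\,2^{-h(A)-\kappa^*(I)} .
\end{equation}

We next bound $\E W_A$. Let $e(A)$ be the number of edges with both ends in $A$, and consider the labellings of these edges. The conditions $t_v\in U_v$, $v\in I$, are $3k\abs I-h(I)$ linear equations. A linear relation among them is a family $c_v\in U_v^\perp$, $v\in I$, such that $\sum_v\inn{c_v,t_v}$ vanishes identically. This says that the $c_v$ agree on the edges inside $I$ and vanish on the edges leaving $I$. So the relations form a space of dimension $\kappa^*(I)$, and the number of labellings satisfying the conditions on $I$ is
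\[
2^{k\,e(A)-3k\abs I+h(I)+\kappa^*(I)} .
\]
The subspaces $U_v$ with $v\in A\setminus I$ are independent of each other and of those on $I$. For a non-zero vector $x\in\V$ we have
\[
\E\left[1_{x\in U_v}2^{-h_v}\right]=\E\left[\frac{2^{3k+h_v}-1}{2^{6k}-1}\,2^{-h_v}\right]\le2^{-3k}.
\]
Since $6\abs A=2e(A)+\abs{\partial A}$, it follows that
\[
\E W_A\le2^{k\,e(A)-3k\abs A}=2^{-k\abs{\partial A}/2}.
\]

Let $\mathcal E$ be the event that $\delta_A\le k\abs{\partial A}/4$ for all $A\in\mathfrak A$. By Lemma \ref{chaining}, $\Prob(\mathcal E)\to1$ as $k\to\infty$. By \eqref{peierlssum}, and by Proposition \ref{coarse} with $j=0$,
\[
\E[\beta1_{\mathcal E}]\le\sum_{n\ge1}e^{Cn}2^{-kn/4}\to0 .
\]
Both estimates are uniform in $\Lambda$, which proves the lemma.
\end{proof}

The theorem follows by using Lemma \ref{peierls} twice, once for the subspaces $U_v$ and once for their duals.

\begin{proof}
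(of Theorem \ref{threethm}) Choose $k$ with $\theta_k\le1/100$. Together $Y$ and $S_{\Lambda_n^c}$ determine $\omega$, and they determine the labelling up to an element of $\K(\Lambda_n)$. So with probability at least $1-\theta_k$ they determine $S_0$, for every $n$.

Let $T$ be the space of values $t_0$ of the finitely supported labellings with $t_v\in U_v$ for all $v\ne0$. Define $T^*$ in the same way using the $U_v^\perp$. These two spaces have the same law, and $T$ is independent of $U_0$. If $\dim T\ge3k$ and $h_0>0$, then $T\cap U_0\ne\set0$, and the event of Lemma \ref{peierls} occurs. By \eqref{htails},
\[
\Prob(\dim T^*\ge3k)=\Prob(\dim T\ge3k)\le20\,\theta_k .
\]

Knowing $Y$ amounts to knowing $\omega$ and the values $\inn{c,S_v}$ for all $v$ and all $c\in U_v^\perp$. The labels are independent and uniform. So a functional $\inn{a,S_0}$ is a fair bit given $Y$, unless it is identically equal to a finite sum $\sum_v\inn{c_v,S_v}$ with $c_v\in U_v^\perp$. Comparing coefficients edge by edge, we see that the latter happens exactly when $a\in T^*+U_0^\perp$. If $\dim T^*<3k$ and $h_0\ge0$, then $T^*+U_0^\perp\ne\V$. In that case some functional of $S_0$ is a fair bit given $Y$, and no value of $S_0$ has conditional probability greater than $1/2$.

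Both conclusions therefore hold with probability at least $1-\theta_k-20\theta_k-\frac12>\frac14$. Finally, the deduction of part 1 of Corollary \ref{filtercor} from case (i) of Theorem \ref{mainthm} is valid in every dimension, so both statements fail for this example.
\end{proof}

We end with three questions that these arguments leave open. Theorem \ref{densitythm} controls arbitrary boundary conditions at most sites of a box. We do not know whether it can be improved to control at a fixed site, which would make every such projection almost Gibbs. The example of Theorem \ref{threethm} uses hard constraints, and we have not constructed one on a full shift. Lastly, translation invariance is essential to our proof, and we make no claim about the conjectures of \cite{RvH15} for inhomogeneous models.

\end{document}
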